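\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\let\ve=\varepsilon
\let\ol=\overline
\let\wh=\widehat

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

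\begin{document}

\title[Algebraic twists to arbitrary moduli]{Algebraic twists of modular forms\\ and sums over primes to arbitrary moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a bound of Burgess strength for sums of Hecke eigenvalues against functions of algebraic origin modulo an arbitrary integer $q$. These functions include hyper-Kloosterman sums, additive and multiplicative characters of rational functions, and products of trace functions. As an application, we show that the same functions cancel with a power saving over the primes up to $q^{3/4+\ve}$, and against the M\"obius function in the same range. This extends to every modulus, with no loss in the range, two theorems proved by Fouvry, Kowalski, and Michel for prime moduli.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Algebraic twists of modular forms}
Let $\lambda(n)$ be the normalized Hecke eigenvalues of a fixed holomorphic or Maa{\ss} cusp form for $\mathrm{SL}_2(\Z)$. Questions about twisted $L$-functions, arithmetic progressions, and Hecke orbits lead to the sums
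\begin{equation}\label{eqS}
\sum_{n\le X}\lambda(n)K(n),
\end{equation}
where $K$ is an essentially bounded function of period $q$. Fourier expansion of $K$ and Wilton's bound give the estimate $(qX)^{1/2+\ve}$, which is useful only for $X>q$. When $K$ is a Dirichlet character, a power saving at $X=q$ amounts to subconvexity for the twisted $L$-function. This was achieved by Duke, Friedlander, and Iwaniec \cite{DFI93}, and the Burgess exponent was reached by Bykovskii \cite{Byk98} and by Blomer and Harcos \cite{BH08}.

Fouvry, Kowalski, and Michel \cite{FKM15} discovered that the multiplicativity of $K$ can be dispensed with. For \emph{prime} $q$, they bounded the smoothed form of \eqref{eqS} by $X^{1/2}q^{3/8+\ve}$ whenever $X\le q$ and $K$ is an isotypic trace function of bounded conductor. Their basic examples make sense for every modulus. Fix $m\ge2$ and quotients $f=f_1/f_2$, $g=g_1/g_2\ne0$ of integer polynomials, let $(a,q)=1$, and let $\chi$ be a character modulo $q$. We consider
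\begin{align}
K(n)&=\chi(g(n))\,e\Big(\frac{af(n)}q\Big),\qquad f''\ne0,\label{eqex1}\\
K(n)&=\chi(g(n)),\qquad \chi\text{ primitive, $g$ with a simple zero or pole in }\C^\times,\label{eqex2}\\
K(n)&=\Kl_m(an;q)=q^{-\frac{m-1}2}\sum_{x_1\cdots x_m\equiv an\ (\mathrm{mod}\ q)}e\Big(\frac{x_1+\dots+x_m}q\Big).\label{eqex3}
\end{align}
Here $K(n)=0$ unless $n$, and those of $f_2(n)$, $g_1(n)$, $g_2(n)$ that occur, are coprime to $q$.

For composite $q$, the known results require a special shape of the modulus. Lin and Michel \cite{LM23} treated trace functions modulo a product of two primes, and their bound is stronger than that of \cite{FKM15} when one prime is near $q^{2/3}$. For high powers of a prime there is the $p$-adic method of Blomer and Mili\'cevi\'c \cite{BM15}. Our first result places no condition on $q$. It applies to the following class, in which $v=v_p$ is the $p$-adic valuation, extended to $\Q_p(x)$ as the Gauss valuation.

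\begin{definition}
Let $D\ge2$. A function $K=\prod_{p^k\parallel q}K_p$ is \emph{$D$-admissible} if each $K_p$ has period $p^k$, vanishes on $p\Z$, and is of one of the following kinds.
\begin{itemize}
\item[(O)] $p^k\le D$ and $|K_p|\le D$.
\item[(A)] $k=1$, $|K_p|\le D$, and outside at most $D$ points $K_p$ equals the trace function $t_p$ of a geometrically irreducible middle-extension sheaf on $\mathbb{A}^1_{\F_p}$, pure of weight $0$ and of conductor at most $D$. The sheaf is not \emph{exceptional}, that is, not geometrically the tensor product of a Kummer sheaf $\mathcal{L}_{\chi(x)}$ and an Artin--Schreier sheaf $\mathcal{L}_{\psi(x)}$, trivial characters included.
\item[(B)] $k\ge2$, and $K_p(n)=\chi(g(n))e(f(n)/p^k)$ with the above convention, where $\chi$ is a character modulo $p^k$ and $f_i,g_i$ have degree at most $D$. For some $c_\chi\in\Z_p$ such that $\chi(z)=e(c_\chi p^{-k}\log z)$ on $1+2p\Z_p$, the function $F=f'+c_\chi g'/g$ satisfies
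\begin{equation}\label{eqnondeg}
p^{v((x^2F')')}\le D.
\end{equation}
\item[(C)] $k\ge2$, and $K_p(n)=\Kl_m(an;p^k)$ for $p\nmid n$, where $2\le m\le D$ and $p\nmid a$.
\end{itemize}
\end{definition}

Condition \eqref{eqnondeg} is the $p$-adic form of the last condition in (A), since $(x^2F')'=0$ exactly when $F=c_1+c_2/x$. Unless they vanish identically, the functions \eqref{eqex1}--\eqref{eqex3} are $D$-admissible for every $q$, with $D$ depending only on $f$, $g$, and $m$; see Lemma~\ref{lemex}.

\begin{theorem}\label{thmmain}
Let $q$ be a positive integer and let $K$ be $D$-admissible modulo $q$. Then, for all $X\ge1$ and $\alpha\in\R$,
\begin{equation}\label{eqmain}
\sum_{n\le X}\lambda(n)K(n)e(\alpha n)\ll X^{\frac12}(q+X)^{\frac38+\ve}.
\end{equation}
The implied constant depends only on $\ve$, $D$, and the cusp form.
\end{theorem}

\begin{remark}
The bound \eqref{eqmain} is nontrivial for $X\ge q^{3/4+\delta}$ and saves $q^{1/8-\ve}$ at $X=q$. Both exponents are those of \cite{FKM15} for prime moduli. They do not depend on the degrees of $f$ and $g$, although the complete sums of \eqref{eqex1} modulo prime powers can be far from square-root size when these degrees are large. The Ramanujan--Petersson conjecture is not used.
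\end{remark}

\subsection{Sums over primes}
For a prime modulus $q$, Fouvry and Michel \cite{FM98} proved that $e(f(p)/q)$ cancels over the primes $p\le X$ once $X\ge q^{6/7+\ve}$. Fouvry, Kowalski, and Michel \cite{FKM14} reached $X\ge q^{3/4+\ve}$ for all non-exceptional trace functions. For general $q$, apart from the classical case of polynomial phases, results with $X<q$ have been obtained one function at a time. We mention the work of Fouvry and Shparlinski \cite{FS11} on $e(a\ol p/q)$, of Korolev \cite{Kor19} on $e((a\ol p+bp)/q)$, and of Friedlander, Gong, and Shparlinski \cite{FGS10} on $\chi(p+a)$. Liu, Shparlinski, and Zhang \cite{LSZ16} treated $\Kl_2(ap;q)$ when $q$ is a power of a fixed odd prime.

The method behind Theorem~\ref{thmmain} also applies to the divisor function, and this gives the range of \cite{FKM14} for all moduli.

\begin{theorem}\label{thmprimes}
For every $D\ge2$ and $\vartheta>0$ there is $\delta=\delta(D,\vartheta)>0$ with the following property. If $q$ is a positive integer, $K$ is $D$-admissible modulo $q$, and $q^{3/4+\vartheta}\le X\le q^{1/\vartheta}$, then
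\[
\sum_{p\le X}K(p)\ll_{D,\vartheta}Xq^{-\delta},\qquad \sum_{n\le X}\mu(n)K(n)\ll_{D,\vartheta}Xq^{-\delta}.
\]
\end{theorem}

In particular, the theorem holds for each of \eqref{eqex1}--\eqref{eqex3}, uniformly in $q$, $a$, and $\chi$. For some special functions or moduli, shorter ranges are known. We have not tried to optimize $\delta$.

\subsection{Notation}
We put $e(z)=e^{2\pi iz}$, and define $e(z)$ for $z\in\Q_p$ through $\Q_p/\Z_p\subset\Q/\Z$. The divisor function is $\tau$. The letter $\ve$ stands for an arbitrarily small positive number, and $\eta$ for a sufficiently small positive number depending on $D$; both may change between occurrences. Implied constants may depend on $\ve$, $D$, and the cusp form. We use without comment that a product of factors $O(k^{O(1)})$ over $p^k\parallel q$ is $O(q^\ve)$.

A prime is \emph{large} if it exceeds a suitable constant depending on $D$, and \emph{small} otherwise. Large primes exceed $D$ and the degrees of all rational functions that occur below.

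\section{Outline of the treatment of twisted sums}

Theorem~\ref{thmmain} follows from two statements. The first writes $K$ in terms of simpler model functions, and the second bounds the twisted sum of a model function. We state them in \S\ref{secstate}, combine them in \S\ref{secdeduce}, and describe their proofs in \S\ref{secsketch}.

\subsection{Model functions and their twisted sums}\label{secstate}
Let $p$ be a prime, $j\ge1$, $\nu\in\{0,1\}$, and $0\le h\le j$. A \emph{packet} of type $(j,\nu)$ at an integer $x$ prime to $p$ is a function $W$ supported on $x+p^j\Z$ such that
\[
W(x+p^jn)=e(an^2/p^\nu)\qquad\text{for some $a$ prime to $p$}.
\]
It has period $p^{j+\nu}$. A \emph{block} of type $(j,\nu,h)$ is a function
\begin{equation}\label{eqblock}
B(n)=\sum_{x\in\mX}c_x\,e(\theta_xn)W_x(n).
\end{equation}
Here $\mX$ is a set of integers prime to $p$ and distinct modulo $p^j$, $c_x\ll1$, $\theta_x\in\R$, and $W_x$ is a packet of type $(j,\nu)$ at $x$. We require the following spacing property.
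\begin{itemize}
\item[(S)] The set $\mX$ can be partitioned into $O(p^{(j-h)/2})$ subsets, on each of which the map $x\mapsto p^{j+\nu}\theta_x \bmod 1$ is an injection into a coset of $p^{-h}\Z/\Z$.
\end{itemize}
A \emph{model function} is a product
\begin{equation}\label{eqmodel}
\mK(n)=e(\alpha n)\prod_{p\mid q_0}t_p(n)\prod_{p\in\mathcal{P}}B_p(n),
\end{equation}
where $\alpha\in\R$, $q_0$ is squarefree, each $t_p$ is as in (A), $\mathcal{P}$ is a finite set of primes not dividing $q_0$, and $B_p$ is a block of type $(j_p,\nu_p,h_p)$. Its parameters are
\begin{equation}\label{eqparam}
\sigma=\prod_{p\in\mathcal P}p^{j_p},\qquad \rho=\prod_{p\in\mathcal P}p^{\nu_p},\qquad s=\prod_{p\in\mathcal P}p^{h_p},\qquad r=q_0\sigma\rho.
\end{equation}
Note that $\rho\mid\sigma$ and $s\mid\sigma$.

\begin{theorem}\label{thmdec}
A $D$-admissible function modulo $q$ is a sum of $O(q^\ve)$ functions $K^*\ll q^\ve$. Each $K^*$ is a linear combination of model functions with $r\sigma\ll q^{1+\ve}$, the coefficients having $\ell^1$-norm $O(q^\ve)$. Moreover, either all these model functions have $rs\gg q^\eta$, or $K^*$ is supported on $O(q^\ve)$ residue classes to a modulus exceeding $q^{1/2}$.
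\end{theorem}

\begin{theorem}\label{thmmodel}
Let $\mK$ be a model function with $r\sigma\ll q^{1+\ve}$, let $X\ge1$, and put $Q=q+X$. Then
\begin{align}
\sum_{n\le X}\lambda(n)\mK(n)&\ll X^{\frac12}Q^{\frac38+\ve},\label{eqmodel1}\\
\sum_{n\le X}\tau(n)\mK(n)&\ll Q^\ve\big(X^{\frac12}q^{\frac38}+X(rs)^{-\frac18}\big).\label{eqmodel2}
\end{align}
\end{theorem}

\subsection{Proof of Theorem \ref{thmmain}}\label{secdeduce}
Multiplication by $e(\alpha n)$ preserves model functions and their parameters. Hence \eqref{eqmain} follows from Theorem~\ref{thmdec} and \eqref{eqmodel1}. \qed

\medskip
We record the corresponding bound for the divisor function. Using \eqref{eqmodel2} in the first alternative of Theorem~\ref{thmdec} and the trivial estimate in the second, we get
\begin{equation}\label{eqtau}
\sum_{n\le X}\tau(n)K(n)\ll(qX)^\ve\big(X^{\frac12}q^{\frac38}+Xq^{-\eta}\big).
\end{equation}

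\subsection{Sketch of the proofs of Theorems \ref{thmdec} and \ref{thmmodel}}\label{secsketch}
In \cite{Byk98,BH08,FKM15}, the given form is regarded as a form of level $q$ and an amplified second moment is estimated. As shown in \cite{FKM15}, this leads to the correlations of the Fourier transform $\wh K$ with its translates by M\"obius transformations. Modulo $p^k$, these sums can have degenerate stationary points, and square-root cancellation then fails.

We therefore work at the smaller level $r$, which typically contains $p^{\lceil k/2\rceil}$ in place of $p^k$. On a residue class modulo $p^{\lfloor k/2\rfloor}$, the phase of $K_p$ is linear up to a quadratic term modulo $p$. This is the origin of packets, and their correlations are essentially Kloosterman sums. Near the inflection points of the phase, the frequencies $\theta_x$ cluster. We sort the classes by their distance to these points and choose the level separately for each distance, so that (S) always holds. Local linearization goes back to Jutila \cite{Jut87} and was developed $p$-adically in \cite{BM15}. Passing to a divisor of the modulus is also the idea of \cite{LM23}.

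For each $p\mid q_0$ there is a group of matrices for which the correlation has no cancellation, and we must count the integer matrices that lie in these groups for all $p$ dividing a given divisor of $q_0$. We use only one property of the groups, proved in \cite{FKM14} for a different purpose: they contain boundedly many upper triangular elements. It implies that the first column of such a matrix almost determines its determinant modulo $p$. This gives a count that is uniform in the divisor, so no case distinction on the factorization of $q$ is needed.

\section{Decomposition for prime power moduli}

In this section we prove Theorem~\ref{thmdec}. We first check the examples.

\begin{lemma}\label{lemex}
Each of the functions \eqref{eqex1}--\eqref{eqex3} is either zero or $D$-admissible, with $D$ depending only on $f$, $g$, and $m$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, each function is a product of functions of the same shape modulo $p^k\parallel q$. Bounded prime powers fall under (O).

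Let $k=1$ with $p$ sufficiently large. The rank one sheaf attached to \eqref{eqex1} is wildly ramified at a finite point or has Swan conductor at least $2$ at infinity. The one attached to \eqref{eqex2} is ramified at a point of $\mathbb{G}_m$. The Kloosterman sheaf is geometrically irreducible of rank $m$ \cite{Katz88}. So (A) holds.

For $k\ge2$ we need only verify \eqref{eqnondeg}. Put $U=(x^2f'')'$ and $V=(x^2(g'/g)')'$. For \eqref{eqex1} we have $U\notin\Q V$. Indeed, otherwise $f'=c_0g'/g+c_1+c_2/x$, and since a derivative has no simple poles, $f'$ would be constant. After clearing denominators, some integral linear form in the coefficients therefore kills $V$ but not $U$. This bounds $p^{v(aU+c_\chi V)}$ for all units $a$ and all $c_\chi\in\Z_p$. For \eqref{eqex2} we have $V\ne0$, and $c_\chi$ is a unit when $p^k>4$.
\end{proof}

\subsection{Phase functions}
Let $k\ge2$. Put $\kappa=1$ if $p$ is large, and let $\kappa\ge3$ be a sufficiently large constant depending on $D$ if $p$ is small. We call $G$ a \emph{phase function of defect $t$} if it has the following form. It is supported on a union $\mU\subset\Z_p^\times$ of classes modulo $p^\kappa$. On each of these classes,
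\[
G(x)=c\,e(\varphi(x)/p^k)
\]
with a constant $c\ll1$ and an analytic function $\varphi$. The derivative $F=\varphi'$ is of one of two kinds.
\begin{itemize}
\item[(R)] On all of $\mU$, $F$ is one quotient of polynomials in $\Z_p[x]$ of degree $O(1)$, whose denominator takes unit values on $\mU$. Here $t=v(F')$.
\item[(M)] $F(x)=b\,y(x)/x$, where $y(x)$ is on each class an analytic branch of $(ax)^{1/m}$. The numbers $a\in\Z_p^\times$, $b\in\Z_p$, and $2\le m\le D$ do not depend on the class. Here $t=v(b)$.
\end{itemize}
We allow $t=\infty$. In case (R), for large $p$ and $x_*\in\mU$, we have
\begin{equation}\label{eqgauss}
v(F-F(x_*))=t.
\end{equation}
To see this for nonconstant $F$, scale $F-F(x_*)$ to have valuation $0$. Its reduction vanishes at $x_*$, so it is nonconstant. It has degree less than $p$, so its derivative is nonzero.

The second assertion of the next lemma is needed only in \S\ref{secprimes}.

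\begin{lemma}\label{lemphase}
Let $K_p$ be of kind {\rm(B)} or {\rm(C)}, with $p^k$ sufficiently large in terms of $D$. Then $K_p$ is a sum of $O(1)$ phase functions with $p^t\le D$. Moreover, there is an integer $E=E(D)\ge1$ such that, for $p\nmid m_1m_2$, the function $K_p(m_1x)\ol{K_p(m_2x)}$ is a sum of $O(1)$ phase functions with $p^t\le Dp^{v(m_1^E-m_2^E)}$.
\end{lemma}

\begin{proof}
\emph{Kind} (B). The function $K_p$ is of kind (R), with $F=f'+c_\chi g'/g$. Put $H=x^2F'$. Then $t=v(H)\le v(H')$, and \eqref{eqnondeg} gives the first claim.

The product is of kind (R) with derivative $m_1F(m_1x)-m_2F(m_2x)$. Its defect is therefore $t=v(H(\zeta x)-H(x))$, where $\zeta=m_1/m_2$. We may assume $t>0$. If $p$ is large, then $v(H')=0$. The reduction of $H$ is thus nonconstant and invariant under $x\mapsto\zeta x$, so $\zeta$ has order $O(1)$ modulo $p$. Hence, for a suitable $E$ and for both large and small $p$, we have $\zeta^E=1+z$ with $v(z)>v(H')$. By telescoping and Taylor's formula,
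\[
t\le v\big(H(\zeta^Ex)-H(x)\big)=v(z)+v(H').
\]

\emph{Kind} (C). We recall the stationary phase evaluation
\begin{equation}\label{eqKl}
\Kl_m(x;p^k)=\sum_{y\in\Z_p,\ y^m=x}\epsilon(y)\,e(my/p^k)\qquad(p\nmid x),
\end{equation}
in which $\epsilon(y)\ll1$ depends only on $y$ modulo $p^{1+2v(m)}$. Split the tuples $(x_i)$ into classes modulo $p^{\lceil k/2\rceil}$. A class contributes zero unless all $x_i$ are congruent modulo $p^{\lfloor k/2\rfloor}$. In that case, with $l=\lfloor k/2\rfloor-v(m)$, there is a unique root $y$ of $y^m=x$ such that all $x_i\equiv y \pmod{p^l}$. This gives \eqref{eqKl} with
\[
\epsilon(y)=p^{-\frac{k(m-1)}2}\sum_{\substack{w_i\equiv1\ (\mathrm{mod}\ p^l)\\ w_1\cdots w_m\equiv1\ (\mathrm{mod}\ p^k)}}e\Big(\frac{y(w_1+\dots+w_m-m)}{p^k}\Big).
\]
Here $\sum w_i\equiv m\pmod{p^{2l}}$, which gives the stated periodicity. The trivial bound shows $\epsilon(y)\ll1$ if $p$ is small or $k$ is even. In the remaining case $\epsilon(y)$ is a normalized Gauss sum of the form $\sum u_i^2$ on the hyperplane $\sum u_i=0$ of $\F_p^m$. This form is nondegenerate because $p\nmid 2m$.

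The first claim follows with $b=1$. For the product, we sort the pairs of roots $(y_1,y_2)$ by the ratio $\zeta=y_1/y_2$, which satisfies $\zeta^m=m_1/m_2$. We obtain phase functions of kind (M) with $b=\zeta-1$, and $v(\zeta-1)\le v(m_1-m_2)$.
\end{proof}

\subsection{From phase functions to blocks}

\begin{lemma}\label{lemblocks}
A phase function of defect $t\le k-2$ is a sum of $O(k^2)$ blocks, each of which satisfies
\begin{equation}\label{eqsizes}
p^{2j+\nu}\ll p^k,\qquad j+\nu+h\ge\eta(k-t).
\end{equation}
\end{lemma}

\begin{proof}
In case (R), write $F'=R_1/R_2$ with $R_1,R_2\in\Z_p[x]$ and $R_2$ unit-valued on $\mU$. For $x\in\mU$, let $l(x)$ be the least integer $l\ge0$ (possibly $\infty$) such that $v(x-\zeta)\le l$ for all roots $\zeta\in\ol{\Q}_p$ of $R_1$. Factoring $R_1$ gives
\begin{equation}\label{eqvF}
v(F'(x))=t+\sum_\zeta\max\{0,v(x-\zeta)\}.
\end{equation}
In case (M), put $l(x)=0$. Here $F'=b(1/m-1)y/x^2$.

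\emph{Step 1: a single disc.} Let $l(x_0)<\lfloor k/2\rfloor$ and $i=l(x_0)+\kappa$. The function $l$ is constant on the disc $x_0+p^i\Z_p$. By factoring $R_1$, or by the binomial series,
\[
F'(x_0+p^iu)=F'(x_0)\Big(1+\sum_{n\ge1}b_nu^n\Big),
\]
where $v(b_n)\ge n$ for large $p$ and $v(b_n)\ge3n$ for small $p$. Integrating twice, we get
\[
\varphi(x_0+p^iu)=\varphi(x_0)+F(x_0)p^iu+\tfrac12F'(x_0)p^{2i}\Theta(u),
\]
with $\Theta(u)\equiv u^2\pmod{2p}$ coefficientwise. Define $h\ge0$, $\nu\in\{0,1\}$, and $j$ by
\[
2h+\nu=\max\{0,\,k-2i-v(F'(x_0)/2)\},\qquad j=i+h.
\]
In the expansion of $\Theta(u_0+p^hn)$ in powers of $n$, the quadratic coefficient has valuation $2h$. The higher ones have valuation at least $3h+1\ge2h+\nu$. So on the class of $x=x_0+p^iu_0$ modulo $p^j$ we have $G(n)=c_xe(\theta_xn)W_x(n)$, with a packet $W_x$ of type $(j,\nu)$ and with $\theta_x\equiv F(x)/p^k\pmod{\Z_p}$. If $h\ge1$, then
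\[
p^{j+\nu}\theta_x\equiv\text{constant}+\text{unit}\cdot p^{-h}\Theta'(u_0).
\]
Since $\Theta'(u)/2\equiv u\pmod p$ coefficientwise, this map is at most two-to-one on $u_0$ modulo $p^h$. Thus one disc accounts for at most two of the subsets in (S).

The first bound in \eqref{eqsizes} is clear. The second holds because $j+\nu+h=i+2h+\nu$ and $v(F'(x_0))\le t+O(i)$.

\emph{Step 2: grouping the discs.} Consider the discs with a given value of $l<\lfloor k/2\rfloor$ and a given pair $(h,\nu)$. Suppose that $l\ge1$ or that $p$ is small. Then there are $O(p)$ such discs, since for $l\ge1$ they lie in $O(1)$ classes modulo $p^l$. Also $j-h=i\ge2$. Hence these discs together form a block.

\emph{Step 3: large $p$ and $l=0$.} Now $i=1$, $v(F'(x))=t$, and $2j+\nu=k-t$ on all the discs. We claim that together they form a block of type $(j,\nu,j)$, for which \eqref{eqsizes} is clear. We can write $F=\text{constant}+\text{unit}\cdot p^tF_1$, where $F_1$ is integral, has unit derivative on these discs, and takes each value modulo $p$ on $O(1)$ of them. In case (R) this follows from \eqref{eqgauss}. In case (M) we take $F_1=y/x$, which satisfies $F_1^m=ax^{1-m}$. Then
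\[
p^{j+\nu}\theta_x\equiv\text{constant}+\text{unit}\cdot p^{-j}F_1(x).
\]
By Hensel's lemma this map is $O(1)$-to-one on $x$ modulo $p^j$, which proves the claim.

\emph{Step 4: the points with $l(x)\ge\lfloor k/2\rfloor$.} These occur only in case (R), and they fill $O(1)$ classes modulo $p^j$, where $j=\lfloor k/2\rfloor+\kappa-1$. The coefficient of $u^n$ in $\varphi(x+p^ju)$ lies in $n^{-1}p^{jn}\Z_p$. For $n\ge2$ it is therefore divisible by $p^k$; when $p$ is large and $n=2$ we also use $v(F'(x))\ge1$, which follows from \eqref{eqvF}. So these classes form a block of type $(j,0,0)$. Since $j\ge k/3$, it satisfies \eqref{eqsizes}.
\end{proof}

\subsection{Proof of Theorem \ref{thmdec}}
If $p^k$ is bounded, then $K_p$ is a combination of $O(1)$ additive characters with bounded coefficients. For the other factors of kind (B) or (C), the phase functions in Lemma~\ref{lemphase} have $t\le k-2$, and we apply Lemma~\ref{lemblocks}. For the other factors of kind (A), we write $K_p=t_p+(K_p-t_p)$. The second term is bounded and supported on $O(1)$ classes, so its Fourier coefficients have $\ell^1$-norm $O(1)$.

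Multiplying out over $p\mid q$ gives the functions $K^*$, and Fourier expansion of the factors just mentioned writes each $K^*$ in terms of model functions. Let $q_1$ be the product of the primes at which $K_p-t_p$ was chosen. By \eqref{eqsizes}, we have $r\sigma\ll q^{1+\ve}$ and $rs\gg(q/q_1)^\eta$. Also $K^*$ is supported on $O(q^\ve)$ classes modulo $q_1$. The two alternatives correspond to $q_1\le q^{1/2}$ and $q_1>q^{1/2}$. \qed

\section{Complete correlation sums}

For functions $W,W'$ of period $r$ and an integer matrix $\gamma=\mat abcd$ with determinant prime to $r$, put
\begin{gather*}
\wh W(z)=\frac1{\sqrt r}\sum_{n \bmod r}W(n)e\Big(-\frac{nz}r\Big),\\
\mC(W,W';\gamma)=\sum_{\substack{z \bmod r\\(a+cz,r)=1}}\wh W(z)\,\ol{\wh{W'}\Big(\frac{b+dz}{a+cz}\Big)}.
\end{gather*}
If $c=0$, orthogonality gives
\begin{equation}\label{eqborel}
\mC(W,W';\gamma)=\sum_{n \bmod r}W(dn)\ol{W'(an)}\,e\Big(\frac{bn}r\Big).
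\end{equation}
If $W$ and $W'$ factor over the prime powers dividing $r$, then so does $\mC$. In each local factor, $\gamma$ is conjugated by an invertible diagonal matrix that depends only on $r$ and the prime.

For the trace functions we quote the following consequence of Deligne's theorem.

\begin{lemma}[Fouvry--Kowalski--Michel]\label{lemFKM}
Let $t_p$ be as in {\rm(A)}. Then $t_p\ll1$ and $\wh t_p\ll1$. There is a subgroup $H_p\subset\mathrm{PGL}_2(\F_p)$, containing $O(1)$ upper triangular elements, such that $\mC(t_p,t_p;\gamma)\ll p^{1/2}$ for $\gamma\notin H_p$.
\end{lemma}

Up to the anti-automorphism that exchanges $a$ and $d$, the group $H_p$ consists of the $\F_p$-points of the Fourier--M\"obius group of the sheaf. The estimates are proved in \cite[\S\S8--9]{FKM15}. The bound for the upper triangular part, valid for non-exceptional sheaves, is proved in \cite[Proposition 3.1 and \S6]{FKM14}.

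If two invertible matrices $\gamma,\gamma'$ have the same first column, then $\gamma^{-1}\gamma'$ is upper triangular with upper left entry $1$. We conclude:
\begin{itemize}
\item[(H)] The matrices in $\mathrm{GL}_2(\F_p)$ with class in $H_p$ and with a given first column have $O(1)$ different determinants.
\end{itemize}

\begin{lemma}\label{lempacket}
Let $W,W'$ be packets of type $(j,\nu)$, regarded as functions modulo $p^{j+\nu}$, and let $p\nmid\det\gamma$. Then $\wh W\ll p^{-j/2}$ and
\[
\mC(W,W';\gamma)\ll p^{-j}p^{\frac{j+\nu}2}\times
\begin{cases}(c,p^j)^{1/2},&p^j\nmid c,\\ p^{(j+\nu)/2},&p^j\mid c.\end{cases}
\]
\end{lemma}

\begin{proof}
Let the packets be at $x$ and $x'$, and put $l=j+\nu$. By the bound for Gauss sums, $\wh W(z)=p^{-j/2}e(-xz/p^l)\xi(z)$, where $\xi\ll1$ has period $p^\nu$. This gives the first claim and the case $p^j\mid c$.

Now let $i=v(c)<j$. We must show that
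\begin{equation}\label{eqpacket}
\sum_{\substack{z \bmod p^l\\ p\nmid a+cz}}\xi_1(z)\,e\Big(\frac{\phi(z)}{p^l}\Big)\ll p^{\frac{l+i}2},\qquad \phi(z)=x'\frac{b+dz}{a+cz}-xz,
\end{equation}
where $\xi_1\ll1$ has period $p^\nu$. With $U=a+cz_0$ we have
\[
\phi(z_0+u)=\phi(z_0)+\Big(\frac{x'\det\gamma}{U^2}-x\Big)u-\frac{x'c\det\gamma}{U^3}\cdot\frac{u^2}{1+cu/U}.
\]

Suppose that $p$ is odd and $l-i\ge2$, and write $z=z_0+pn$. The nonlinear part of the phase is a unit times $p^{i+2}$ times a series congruent to $n^2$ modulo $p$. Hence the sum over $n$ modulo $p^{l-1}$ vanishes unless $xU^2\equiv x'\det\gamma\pmod{p^{i+1}}$. In that case it has a single nondegenerate stationary point, and its modulus is $p^{l-1-(l-i-2)/2}=p^{(l+i)/2}$; see \cite[Lemmas 12.2 and 12.3]{IK04}. As $x$ and $x'$ are units, the congruence has at most two solutions $z_0$ modulo $p$. This proves \eqref{eqpacket}.

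For $p=2$, the same argument applies to each of the classes $z_0$ modulo $4$, and \eqref{eqpacket} is trivial when $l-i$ is bounded.

Finally, let $p$ be odd and $l-i=1$. Then $\nu=0$ and $\xi_1$ is constant. If $i=0$, the sum is a Kloosterman sum modulo $p$ with unit arguments, and Weil's bound applies. If $i\ge1$, then $\phi$ is modulo $p^l$ a quadratic polynomial whose leading coefficient has valuation $i$, and we use the bound for Gauss sums.
\end{proof}

Now let $\mK$ and $Q$ be as in Theorem~\ref{thmmodel}. Multiplying out the blocks, we write
\begin{equation}\label{eqKx}
\mK(n)=\sum_{x\in\mX}e\Big(\frac{\beta_xn}r\Big)K_x(n).
\end{equation}
Here $\mX$ is the product of the local index sets, $\beta_x\in\R$, and $K_x$ has period $r$. It is a constant $O(Q^\ve)$ times the product of the $t_p$ and of one packet for each $p\mid\sigma$. The $K_x$ have disjoint supports, so
\begin{equation}\label{eqsup}
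\mK\ll Q^\ve,\qquad \wh K_x\ll Q^\ve\sigma^{-\frac12}.
\end{equation}
By (S), the set $\mX$ is a disjoint union of $O(Q^\ve(\sigma/s)^{1/2})$ subsets, on each of which $x\mapsto\beta_x \bmod 1$ is an injection into a coset of $s^{-1}\Z/\Z$. We call these subsets \emph{spaced}.

We absorb the diagonal conjugations into the groups $H_p$, which preserves (H). Then Lemmas \ref{lemFKM} and \ref{lempacket} give
\begin{equation}\label{eqcorr}
\mC(K_{x_1},K_{x_2};\gamma)\ll\frac{Q^\ve}{\sigma}\big(r\,u\,w\min\{w,\rho\}\big)^{\frac12},\qquad u=\prod_{\substack{p\mid q_0\\ \gamma\in H_p}}p,\quad w=(c,\sigma).
\end{equation}

\section{Proof of Theorem \ref{thmmodel}}\label{secamp}

In this section $\lambda$ may also denote $\tau$. We carry out the amplification of \cite{FKM15} at level $r$. We use Poincar\'e series in place of the Kuznetsov formula; a related formulation for prime moduli is in \cite{Nad24}.

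\subsection{Reduction to values of an automorphic form}
Let $G=\mathrm{PGL}_2^+(\R)$ and $\Gamma=\mathrm{PSL}_2(\Z)$, and let $\mM_n$ be the set of integer matrices of determinant $n$ modulo $\pm1$. For $\xi\in G$, let $\hgt(\xi)$ be the largest imaginary part in the $\Gamma$-orbit of $\xi i$. Let $\Phi$ be the lift to $\Gamma\backslash G$ of the cusp form, or of the Eisenstein series with Hecke eigenvalues $\tau(n)$. Then
\[
\Phi\mat yx01=\sum_{n\in\Z}c_n(y)e(nx),\qquad c_n(y)=\frac{\lambda(n)}{\sqrt n}\mathcal{W}(ny)\quad(n\ge1),
\]
where $\mathcal W$ is smooth and has no zero on some interval $[y_0,2y_0]$. For primes $\ell$,
\begin{equation}\label{eqhecke0}
\sum_{A\in\Gamma\backslash\mM_\ell}\Phi(A\xi)=\ell^{\frac12}\lambda(\ell)\Phi(\xi).
\end{equation}
The function $\Phi$ is bounded in the cuspidal case, and $\Phi\ll\hgt^{1/2}\log(2\hgt)$ in the Eisenstein case. By a lemma of Harish-Chandra \cite[\S2]{Bor97}, there is $\mathsf{k}_0\in C_c^\infty(G)$ such that $\Phi(\xi)=\int_G\Phi(\xi\xi')\mathsf{k}_0(\xi')\,d\xi'$.

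It suffices to treat sums over subintervals of $[X,2X]$. We may assume $X\ge q^{3/4}$, since otherwise $\sum_{n\le2X}|\lambda(n)|\ll X^{1+\ve}$ is enough. Put
\[
Y=X/y_0,\qquad y=r/Y,\qquad S=s+1/y,\qquad T=\sum_{n\in\Z}c_n(1/Y)\mK(n).
\]
We detect an interval by additive characters, which changes only $\alpha$ in \eqref{eqmodel}, and then remove $n^{-1/2}\mathcal W(n/Y)$ by partial summation. This shows that the sums in question are
\begin{equation}\label{eqred}
\ll X^{\frac12}\log(2X)\,\sup_\alpha|T|.
\end{equation}

The cosets $\Gamma M$ of primitive matrices $M\in\mM_r$ correspond to the points $\omega\in\mathbb{P}^1(\Z/r\Z)$ through $\omega=\Z^2M/r\Z^2$, where vectors are rows. Choose representatives $M_\omega$, with $M_{(1:z)}=\mat1z0r$. For a function $\psi$ on $\mathbb{P}^1(\Z/r\Z)$ and an integer matrix $A$ with determinant prime to $r$, put
\[
(A\psi)(\omega)=\psi(\omega A),\qquad \Phi[\psi](\xi)=\sum_\omega\psi(\omega)\Phi(M_\omega\xi).
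\]
This is a unitary left action, and $\Phi[\gamma\psi](\gamma\xi)=\Phi[\psi](\xi)$ for $\gamma\in\Gamma$.

Let $\ell\nmid r$ be prime and $A\in\mM_\ell$. Then $\Z^2M_\omega A=\Z^2M_{\omega A}\cap\Z^2A$. For fixed $\omega'$, the lattices $\Z^2M_{\omega'}\cap\Z^2A$ with $A\in\Gamma\backslash\mM_\ell$ are the sublattices of index $\ell$ in $\Z^2M_{\omega'}$. Hence \eqref{eqhecke0} gives
\begin{equation}\label{eqhecke}
\sum_{A\in\Gamma\backslash\mM_\ell}\Phi[A\psi](A\xi)=\ell^{\frac12}\lambda(\ell)\Phi[\psi](\xi).
\end{equation}

Define $\psi_x(1:z)=\wh K_x(z)$, and let $\psi_x$ vanish at the other points. Then $\langle\psi_{x_1},\gamma\psi_{x_2}\rangle=\mC(K_{x_1},K_{x_2};\gamma)$, and \eqref{eqKx} becomes
\begin{equation}\label{eqT}
r^{\frac12}T=\sum_{x\in\mX}\Phi[\psi_x](\xi_x),\qquad \xi_x=\mat{y}{\beta_x}01.
\end{equation}

\subsection{Amplification}
Let $Q^\ve\le L\le Q$, and let $\ell$ run over the primes in $(L,2L]$ that do not divide $r$. We may assume that $Q$ is large. Then
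\[
\mathcal{A}=\sum_\ell|\lambda(\ell)|\gg LQ^{-\ve}.
\]
For $\tau$ this is clear. For cusp forms it follows by H\"older's inequality from $\sum\lambda(\ell)^2\gg L/\log L$ and $\sum\lambda(\ell)^4\ll L^{1+\ve}$. These are the prime number theorem and the Rankin--Selberg bound for the symmetric square lift; see \cite{GJ78} and \cite[Chapter 5]{IK04}.

Let $\epsilon_\ell$ be the sign of $\lambda(\ell)$, and define the vector-valued Poincar\'e series
\[
P(\xi)=\sum_\ell\frac{\epsilon_\ell}{\sqrt\ell}\sum_{x\in\mX}\sum_{A\in\mM_\ell}\mathsf{k}_0(\xi_x^{-1}A^{-1}\xi)\,A\psi_x.
\]
By \eqref{eqhecke}, \eqref{eqT}, and unfolding,
\[
\mathcal{A}\,r^{\frac12}T=\int_{\Gamma\backslash G}\Phi[P(\xi)](\xi)\,d\xi.
\]
On the support of $P$, all the points $M_\omega\xi$ have height $Q^{O(1)}$. The integral of $|\Phi|^2$ over this range of heights is $O(Q^\ve)$. The correspondence $\xi\mapsto\{M_\omega\xi\}$ multiplies integrals by its degree, which is $O(rQ^\ve)$. So the Cauchy--Schwarz inequality and a second unfolding give
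\begin{equation}\label{eqCS}
|T|^2\ll\frac{Q^\ve}{L^2}\sum_{\ell_1,\ell_2}\frac{\epsilon_{\ell_1}\epsilon_{\ell_2}}{\sqrt{\ell_1\ell_2}}
\sum_{\substack{A_1\in\Gamma\backslash\mM_{\ell_1}\\A_2\in\mM_{\ell_2}}}\ \sum_{x_1,x_2\in\mX}\mathsf{k}(\xi_{x_1}^{-1}\gamma\xi_{x_2})\,\mC(K_{x_1},K_{x_2};\gamma).
\end{equation}
Here $\gamma=\mat abcd=\ell_1A_1^{-1}A_2\in\mM_{\ell_1\ell_2}$, and $\mathsf{k}(\xi)=\int_G\mathsf{k}_0(\xi')\ol{\mathsf{k}_0(\xi^{-1}\xi')}\,d\xi'$ is smooth and compactly supported.

For given $\ell_1,\ell_2$, a matrix $\gamma$ occurs once for each $A_1$ with $A_1\gamma\equiv0\pmod{\ell_1}$. Thus it occurs exactly once, unless $\ell_1=\ell_2$ and $\gamma\in\ell_1\Gamma$, when it occurs $\ell_1+1$ times. Writing $\beta_i=\beta_{x_i}$, we have
\begin{equation}\label{eqconj}
\xi_{x_1}^{-1}\gamma\xi_{x_2}=\begin{pmatrix}a-\beta_1c&\big(a\beta_2+b-\beta_1(c\beta_2+d)\big)/y\\ cy&d+\beta_2c\end{pmatrix}.
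\end{equation}
On the support of $\mathsf{k}$, all four entries are $O(\sqrt{\det\gamma})$.

\subsection{The terms with $c=0$}
Fix positive $a,d$ with $ad=\ell_1\ell_2$ or $ad=1$, and put $\mathsf{k}_1(t)=\mathsf{k}\mat{a/d}{t}01$. This function vanishes unless $a\asymp d$. By \eqref{eqborel}, Poisson summation in $b$, and \eqref{eqKx},
\begin{align*}
\sum_{x_1,x_2}\sum_{b\in\Z}\mathsf{k}_1\Big(\frac{b+a\beta_2-d\beta_1}{dy}\Big)\mC(K_{x_1},K_{x_2};\gamma)
=dy\sum_{n\in\Z}\mK(dn)\ol{\mK(an)}\int_\R\mathsf{k}_1(t)\,e\Big(\frac{n\,d\,y\,t}r\Big)\,\mathrm{d}t.
\end{align*}
By \eqref{eqsup}, this is $O(Q^\ve(r+dy))$. The case $ad=1$ accounts for the extra multiplicity $\ell_1$ of the matrices in $\ell_1\Gamma$. So the terms with $c=0$ contribute to \eqref{eqCS} at most
\begin{equation}\label{eqdiag}
O\big(Q^\ve(r/L+y)\big).
\end{equation}

\subsection{The terms with $c\neq0$}
Fix two spaced subsets $\mX_1,\mX_2$ and divisors $u\mid q_0$, $w\mid\sigma$. Let $\mN(u,w)$ be the number of tuples $(\ell_1,\ell_2,A_1,A_2,x_1,x_2)$ in \eqref{eqCS} with $x_i\in\mX_i$ such that
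\[
\mathsf{k}(\xi_{x_1}^{-1}\gamma\xi_{x_2})\ne0,\qquad c\ne0,\qquad w\mid c,\qquad \gamma\in H_p\ \text{ for all }p\mid u.
\]
We prove the following lemma in \S\ref{seccount}.

\begin{lemma}\label{lemcount}
We have
\begin{align}
\mN(u,w)&\ll Q^\ve\,\frac{sSL^2}w\Big(1+\frac{L^2}u\Big),\label{eqcount1}\\
\mN(u,w)&\ll Q^\ve\big(s^2L^4+SL^3\big).\label{eqcount2}
\end{align}
\end{lemma}

There are $O(Q^\ve\sigma/s)$ pairs of spaced subsets. By \eqref{eqcorr}, the terms with $c\ne0$ therefore contribute
\[
\ll\frac{Q^\ve r^{\frac12}}{sL^3}\max_{\mX_1,\mX_2,u,w}\mN(u,w)\big(uw\min\{w,\rho\}\big)^{\frac12}.
\]
By Lemma~\ref{lemcount},
\[
\mN(u,w)\ll Q^\ve\Big(\frac{sSL^2}w+\min\Big\{\frac{sSL^4}{uw},\ s^2L^4+SL^3\Big\}\Big).
\]
For the first term we bound the weight $(uw\min\{w,\rho\})^{1/2}$ by $q_0^{1/2}w$. We treat the minimum in two ways. We may take its first entry and bound the weight by $uw$. We may also take the geometric mean of its entries and bound the weight by $(uw\rho)^{1/2}$. Together with \eqref{eqdiag}, this gives
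\begin{equation}\label{eqfinal}
|T|^2\ll Q^\ve\Big(\frac rL+y+\frac{S\sqrt{rq_0}}L+\min\Big\{LS\sqrt r,\ \sqrt{\rho r}\Big(L\sqrt{sS}+S\sqrt{L/s}\Big)\Big\}\Big).
\end{equation}

\subsection{Choice of the amplifier}
We now suppress factors $Q^\ve$, including in the choice of $L$. Since $X\ge q^{3/4}$, we have $y\ll q^{1/4}$.

\emph{Proof of \eqref{eqmodel2}.} Take $L=(r/s)^{1/4}$. We have $q_0\le r/s$ and $S=(rs+Y)/r$. So \eqref{eqfinal}, with the first entry of the minimum, gives
\[
|T|^2\ll q^{\frac14}+(rs+Y)(rs)^{-\frac14}\ll q^{\frac34}+X(rs)^{-\frac14}.
\]
By \eqref{eqred}, this proves \eqref{eqmodel2}.

\emph{Proof of \eqref{eqmodel1}.} We must show that $|T|^2\ll Q^{3/4}$. Now $\Phi$ is bounded, and $|\mX|\ll(s\sigma)^{1/2}$. Hence \eqref{eqT} and \eqref{eqsup} give $|T|^2\ll rs$, and we may assume that $rs\ge Q^{3/4}$. Take
\[
L=\max\big\{1,\ Q^{\frac14}(\sigma\rho)^{-\frac12}\big\}.
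\]
Recall that $\rho,s\le\sigma$ and $r\sigma\ll Q$, so that $S\ll Q/r$. Therefore
\[
\frac rL\le r\sigma Q^{-\frac14}\ll Q^{\frac34},\qquad \frac{S\sqrt{rq_0}}L\ll\frac{Q}{L\sqrt{\sigma\rho}}\le Q^{\frac34}.
\]
If $\sigma\rho\ge Q^{1/2}$, then $L=1$ and $r\ge Q^{1/2}$. The first entry of the minimum in \eqref{eqfinal} is then $\ll Qr^{-1/2}\le Q^{3/4}$. Otherwise $L=Q^{1/4}(\sigma\rho)^{-1/2}$ and $\rho L\le Q^{1/4}$, so the second entry is
\[
\ll L\sqrt{\rho sQ}+Q\Big(\frac{\rho L}{rs}\Big)^{\frac12}\ll Q^{\frac34}.
\]
This proves Theorem~\ref{thmmodel}, subject to Lemma~\ref{lemcount}. \qed

\section{Counting integer matrices}\label{seccount}

In this section we prove Lemma~\ref{lemcount}. By \eqref{eqconj}, every matrix counted satisfies
\begin{equation}\label{eqbox}
0<|c|\ll L/y,\qquad |a-\beta_1c|\ll L.
\end{equation}
In particular, we may assume that $y\ll L$.

\subsection{Counting by the first column}
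We prove \eqref{eqcount1}. Fix $x_1$, for which there are at most $s$ choices.

First consider a coset $\{\gamma_0\mat1n01:n\in\Z\}$. If one of its elements is counted together with $x_2$, then $\beta_2+n+iy$ is at bounded hyperbolic distance from $\gamma_0^{-1}(\beta_1+iy)$. So $\beta_2+n$ lies in an interval of length $O(y)$. Since $\mX_2$ is spaced, the coset yields $O(1+sy)=O(Sy)$ pairs $(\gamma,x_2)$.

Write the first column of $\gamma$ as $\delta(a',c')$ with $\delta\ge1$ and $a',c'$ coprime. Then $\delta\mid\ell_1\ell_2$, so $w\mid c'$ and $\delta\asymp\Delta$ for some $\Delta\in\{1,L,L^2\}$. By \eqref{eqbox}, the number of vectors $(a',c')$ is
\[
\ll\frac{L}{\Delta yw}\Big(1+\frac L\Delta\Big).
\]
The matrices with a given first column and determinant form $\delta$ cosets of the above kind.

The matrix $\delta^{-1}\gamma$ has first column $(a',c')$. By (H), its determinant $\ell_1\ell_2/\delta^2$ lies in one of $O(Q^\ve)$ classes modulo $u$ determined by $(a',c')$. This leaves $O(Q^\ve(1+L^2/u))$ pairs $(\ell_1,\ell_2)$ when $\delta=1$ or $\delta=\ell_1\ell_2$, and $O(Q^\ve L(1+L/u))$ pairs when $\delta$ is prime. In all three cases, the number of $(\ell_1,\ell_2,\gamma,x_2)$ is
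\[
\ll Q^\ve\,\frac{SL^2}w\Big(1+\frac{L^2}u\Big).
\]

It remains to include the multiplicity $\ell+1$ of the matrices $\gamma=\ell\gamma'$ with $\gamma'\in\Gamma$. There are $O(1/(yw))$ choices for the first column of $\gamma'$, and hence $O(S/w)$ pairs $(\gamma',x_2)$. Summing over $\ell$ gives $O(SL^2/w)$. This proves \eqref{eqcount1}.

\subsection{Counting by heights}
We prove \eqref{eqcount2}, and now discard the congruence conditions. Let $\mathcal B$ be a coset of $N^{-1}\Z/\Z$ in $\R/\Z$, and suppose that $N$ and $1/t$ are at most $Q^{O(1)}$. We claim that
\begin{equation}\label{eqheight}
\sum_{\beta\in\mathcal B}\hgt(\beta+it)^{\frac12}\ll Q^\ve\big(N+Nt^{\frac12}+t^{-\frac12}\big).
\end{equation}
Indeed, with $\|\cdot\|$ denoting the distance to the nearest integer,
\[
\hgt(\beta+it)^{\frac12}\le1+t^{\frac12}+\sum_{1\le c\le t^{-1/2}}\frac{t^{\frac12}}{\max\{ct,\|c\beta\|\}}.
\]
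The numbers $c\beta$ run $(c,N)$ times over a progression of step $(c,N)/N$. So the sum over $\beta$ of the term indexed by $c$ is $O\big((c,N)c^{-1}t^{-1/2}+Nt^{1/2}\log 2N\big)$. Summing over $c$ gives \eqref{eqheight}.

For $\xi,\xi'\in G$, the number of elements of $\Gamma$ that move $\xi'$ to within a bounded distance of $\xi$ is $O(\hgt(\xi))$, and it is zero unless $\hgt(\xi)\asymp\hgt(\xi')$. We apply this to $A_1\xi_{x_1}$ and $A_2\xi_{x_2}$ and obtain
\[
\mN(u,w)\ll\prod_{i=1}^2\Big(\sum_\ell\sum_{A\in\Gamma\backslash\mM_\ell}\sum_{x\in\mX_i}\hgt(A\xi_x)^{\frac12}\Big).
\]
For $A=\mat1b0\ell$ with $b$ modulo $\ell$, we use \eqref{eqheight} with $N=s\ell$ and $t=y/\ell$. For $A=\mat\ell001$, we use it with $N=s$ and $t=\ell y$, noting that $\ell\nmid s$. Since $y\ll L$, each of the two factors is $O\big(Q^\ve L(sL+\sqrt{L/y})\big)$. This proves \eqref{eqcount2}, and completes the proofs of Lemma~\ref{lemcount} and Theorem~\ref{thmmain}. \qed

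\section{Estimation of the sums over primes}\label{secprimes}

We first obtain linear and bilinear estimates from the local decompositions, and then combine them with \eqref{eqtau}. Throughout, $X\le q^{O(1)}$, and implied constants may depend on $\vartheta$.

\subsection{Linear and bilinear sums}

\begin{lemma}\label{lemPV}
There is an integer $E=E(D)\ge1$ such that the following holds. If $K$ is $D$-admissible modulo $q$, $N\ge1$, and $(m_1m_2,q)=1$, then
\begin{align}
\sum_{n\le N}K(n)&\ll q^\ve\big(q^{\frac12}+Nq^{-\eta}\big),\label{eqPV1}\\
\sum_{n\le N}K(m_1n)\ol{K(m_2n)}&\ll q^\ve\big(q^{\frac12}+Nq^{-\eta}(m_1^E-m_2^E,q)\big).\label{eqPV2}
\end{align}
\end{lemma}

\begin{proof}
Call a function \emph{$R$-flat} if it is a convex combination of functions
\[
R^{-\frac12}\sum_{b \bmod R}c_b\,e\big((\alpha+b/R)n\big),\qquad \alpha\in\R,\quad |c_b|\le1.
\]
The sum of such a function over $n\le N$ is $O(NR^{-1/2}+R^{1/2}\log2R)$. For coprime $R_1,R_2$, the product of an $R_1$-flat and an $R_2$-flat function is $R_1R_2$-flat.

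Let $G_p$ be the factor at $p^k\parallel q$ of the summand. Put $\Delta_p=1$ for \eqref{eqPV1} and $\Delta_p=(m_1^E-m_2^E,p^k)$ for \eqref{eqPV2}. It suffices to write $G_p$ as a sum of $O(k^2)$ functions $C\cdot G$, where $G$ is $R$-flat, $R\ll p^k$ is a power of $p$, and
\begin{equation}\label{eqflat}
CR^{\frac12}\ll p^{\frac k2},\qquad CR^{-\frac12}\ll p^{-\eta k}\Delta_p.
\end{equation}
This is trivial when $p^k$ is bounded.

Let $K_p$ be of kind (A). By Lemma~\ref{lemFKM}, it is a bounded multiple of a $p$-flat function. By \eqref{eqborel}, the same holds for $K_p(m_1n)\ol{K_p(m_2n)}$ after we remove the $O(1)$ frequencies for which $\mat{m_2}b0{m_1}\in H_p$. Each of these gives a bounded multiple of a $1$-flat function. The upper triangular part of $H_p$ is a group of order $O(1)$. So, for a suitable $E$, such frequencies occur only when $\Delta_p=p$. Thus \eqref{eqflat} holds.

For kinds (B) and (C), Lemma~\ref{lemphase} reduces us to a phase function whose defect satisfies $p^{\min\{t,k\}}\ll\Delta_p$. Suppose that $t\le k-2$, and apply Lemma~\ref{lemblocks}. The Fourier coefficients of a packet are $O(p^{-j-\nu/2})$. Hence, by (S), a block is a bounded multiple of a $p^{j+\nu+h}$-flat function, and \eqref{eqflat} follows from \eqref{eqsizes}.

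Suppose finally that $t\ge k-1$, so that $\Delta_p\gg p^{k/2}$. For large $p$, the derivative $F$ is constant modulo $p^{k-1}$; in case (R) this is \eqref{eqgauss}. The phase function is then an additive character times a bounded function of period $p$. For small $p$, the phase is linear modulo $p^k$ on each of the $O(1)$ classes modulo $p^\kappa$. In both cases we may take $R=p$ and $C\ll p^{1/2}$, which satisfies \eqref{eqflat} because $k\ge2$.
\end{proof}

\begin{lemma}\label{lemII}
Let $K$ be $D$-admissible modulo $q$, let $1\le M\le X$, and let $a_m,b_n\ll q^\ve$. Then
\[
\sum_{M<m\le2M}\ \sum_{n\le X/m}a_mb_nK(mn)\ll q^\ve X\Big(\frac1M+q^{-\eta}+\frac{Mq^{1/2}}X\Big)^{\frac12}.
\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, the square of the sum is
\[
\ll q^\ve\frac XM\sum_{\substack{M<m_1,m_2\le2M\\(m_1m_2,q)=1}}\Big|\sum_{n\le X/\max\{m_1,m_2\}}K(m_1n)\ol{K(m_2n)}\Big|.
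\]
Let $\eta$ be as in \eqref{eqPV2}. The congruence $x^E\equiv1$ has $O(q^\ve)$ solutions modulo any divisor of $q$. So there are $O(q^\ve M(1+Mq^{-\eta/2}))$ pairs with $(m_1^E-m_2^E,q)>q^{\eta/2}$. We estimate these trivially and apply \eqref{eqPV2} to the others.
\end{proof}

\subsection{Proof of Theorem \ref{thmprimes}}
By partial summation, it is enough to bound $\sum_{n\le X}\Lambda(n)K(n)$ and $\sum_{n\le X}\mu(n)K(n)$ for every $\vartheta>0$. Put $Z=X^{1/3}$, and let $\mu_Z$ and $1_Z$ be the restrictions of $\mu$ and $1$ to $[1,Z]$. On $[1,X]$ we have Heath-Brown's identities \cite{HB82}
\begin{align*}
\mu&=3\mu_Z-3\,\mu_Z^{*2}*1+\mu_Z^{*3}*\tau,\\
\Lambda&=3\,\mu_Z*\log-\tfrac32\,\mu_Z^{*2}*(\tau\log)+\tfrac13\,\mu_Z^{*3}*(\tau_3\log),
\end{align*}
where $\tau_3=1*1*1$. Since $(1-1_Z)^{*3}$ vanishes on $[1,X]$, we also have there
\[
\tau_3=3\cdot1_Z*\tau-3\cdot1_Z^{*2}*1+1_Z^{*3}.
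\]
We distribute the logarithms among the variables. Both sums then become combinations of $O(1)$ sums
\[
\sum_{m_1,\dots,m_J\le Z}a_1(m_1)\cdots a_J(m_J)\sum_{n\le X/(m_1\cdots m_J)}b(n)K(m_1\cdots m_Jn).
\]
Here $J\le6$, $a_i\ll q^\ve$, and $b$ is one of $1$, $\log$, $\tau$, $\tau\log$, or the indicator of $n=1$. Put $M_0=q^{\vartheta/24}$.

\emph{Case I: some $m_i$ exceeds $M_0$.} We take the first such variable as $m$ and merge all the others. Lemma~\ref{lemII} applies with $M_0\le M\le X^{1/3}$, and
\[
Mq^{\frac12}/X\le q^{\frac12}X^{-\frac23}\le q^{-\frac{2\vartheta}3}.
\]
These terms contribute $O\big(q^\ve X(q^{-\vartheta/48}+q^{-\eta})\big)$.

\emph{Case II: all $m_i$ are at most $M_0$.} Then $m=m_1\cdots m_J\le q^{\vartheta/4}$. We may assume $(m,q)=1$, in which case $n\mapsto K(mn)$ is again $D$-admissible. We apply \eqref{eqtau} or \eqref{eqPV1} to the sum over $n$, removing any logarithm by partial summation. These terms contribute
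\[
\ll q^\ve\big(q^{\frac\vartheta4}X^{\frac12}q^{\frac38}+Xq^{-\eta}\big)\ll q^\ve X\big(q^{-\frac\vartheta4}+q^{-\eta}\big).
\]
The two cases together prove Theorem~\ref{thmprimes}. \qed

\end{document}
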